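\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The equations which satisfy the ACF estimate]{Two-phase problems: a characterization of the equations which satisfy the Alt--Caffarelli--Friedman estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homogeneous, uniformly elliptic equations $\F(D^2u)=0$ for which the main consequences of the Alt--Caffarelli--Friedman monotonicity formula are valid. The product estimate for the two phases, the Friedland--Hayman bound on their growth, and the Lipschitz continuity of solutions to all two-phase problems are each equivalent to the rotation invariance of the equation in some linear system of coordinates. For every other equation we construct a solution with unbounded gradient, whose free boundary is a $C^1$ graph and whose transmission condition is linear with a continuous coefficient. No smoothness or convexity of $\F$ is assumed.
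\end{abstract}

\maketitle

\section{Introduction}

We study the optimal regularity of solutions to the two-phase problem
\begin{equation}\label{fb}
\begin{cases}
\F(D^2u)=0 & \text{in } \{u>0\}\cup\{u\le 0\}^\circ,\\[2pt]
|\nabla u^+|=G(|\nabla u^-|,\nu,x) & \text{on } F(u):=\p\{u>0\}\cap B_1,
\end{cases}
\end{equation}
in the unit ball $B_1\subset\R^n$, $n\ge2$. Here $\nu$ is the unit normal to the free boundary $F(u)$ which points to the positive phase. The operator $\F$ is uniformly elliptic and \emph{homogeneous}, that is $\F(tM)=t\F(M)$ for $t\ge0$, as are the Bellman and Isaacs operators. We say that $G(t,\nu,x)\ge0$ is \emph{admissible} if it is continuous on $[0,\infty)\times \p B_1\times\overline B_1$, strictly increasing in $t$, and tends uniformly to $\infty$ as $t\to\infty$.

For the Laplacian, solutions are Lipschitz continuous for every admissible $G$. This fact underlies Caffarelli's theory \cite{C1,C2,C3}. It comes from the monotonicity formula of Alt, Caffarelli and Friedman (ACF) \cite{ACF}, which in turn rests on the Friedland--Hayman inequality \cite{FH}. The formula bounds the product of the slopes of $u^+$ and $u^-$ without using the free boundary condition, and so the two slopes cannot both be large.

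Much work has gone into extending this principle or replacing it. There are almost monotone versions for linear equations \cite{CJK,MP} and for the Neumann condition in convex domains \cite{BJR}. The existence results \cite{W,STV} for concave operators rely on the linear formula, which applies when $u^+$ and $u^-$ are subsolutions of a common linear equation, see \cite[Remark 3.1]{BDS}. For two different linear operators the formula loses its sharp exponent \cite{ST}.

The arguments which avoid the formula make use of the free boundary condition. Caffarelli, De Silva and Savin \cite{CDS} treated the plane by a topological method. In all dimensions, De Silva and Savin \cite{DS1} proved Lipschitz continuity when $G$ is asymptotically linear, and they classified global solutions for concave operators in \cite{DS2}. The method of \cite{DS1} has been carried to the Neumann problem in convex cones by Beck, De Silva and Savin \cite{BDS}, and recently to the $p$-Laplacian with right hand side \cite{FL} and to singular perturbations \cite{NST}. These works start from the absence of an ACF formula for nonlinear equations. They leave open whether the estimate given by the formula is true for such equations.

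In this paper we answer this question for every homogeneous operator.

\begin{defn}\label{iso}
We say that $\F$ is \emph{isotropic} if, after a linear change of variables, the set $\{M:\F(M)=0\}$ is invariant under conjugation by orthogonal matrices.
\end{defn}

In other words, in suitable coordinates the equation involves only the eigenvalues of $D^2u$. Linear operators with constant coefficients and the Pucci operators are isotropic. Our main result is the following.

\begin{thm}\label{main}
Let $\F$ be uniformly elliptic and homogeneous. The following are equivalent.

\smallskip
a) $\F$ is isotropic.

\smallskip
b) \emph{(ACF estimate)} There is a constant $C$ such that every bounded $u\in C(B_1)$ with $\F(D^2u)=0$ in $\{u\ne0\}$ satisfies
$$u^+(x)\,u^-(y)\le C\,\|u^+\|_{L^\infty}\|u^-\|_{L^\infty}\,|x-y|^2,\qquad x,y\in B_{1/2}.$$

c) \emph{(Friedland--Hayman bound)} There is no function $u$ as in b) and no $\beta<1$ such that $\sup_{B_r}u^+\ge r^\beta$ and $\sup_{B_r}u^-\ge r^\beta$ for all small $r$.

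\smallskip
d) For every admissible $G$, all viscosity solutions of \eqref{fb} are locally Lipschitz.

\smallskip
e) For every positive $g\in C(\overline B_1)$, all viscosity solutions of \eqref{fb} with $G=g(x)\,t$ are locally Lipschitz.
\end{thm}

The sufficiency of a) is the easier half, and we include its short proof in order to have the equivalence. The substance of the theorem is the necessity. It says that any lack of isotropy produces singular solutions, and that these can be found arbitrarily close to a flat interface.

\begin{thm}\label{main2}
Let $\F$ be uniformly elliptic, homogeneous and not isotropic, and let $\delta\in(0,1)$. Then there exists $u\in C(\overline B_1)$, with $\F(D^2u)=0$ in $\{u\ne0\}$, which has the following properties. The set $\{u=0\}=F(u)$ is a graph through the origin with Lipschitz constant at most $\delta$, smooth away from the origin. The function $u$ is $C^1$ up to $F(u)\setminus\{0\}$ from either side, and there
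$$|\nabla u^+|=g(x)\,|\nabla u^-|,\qquad |g-1|\le\delta.$$
Moreover, for $r\in(0,1)$ and $x\in B_1\setminus F(u)$,
\begin{equation}\label{blow}
\sup_{B_r}u^\pm\ge c\,r\,H(r),\qquad |\nabla u(x)|\ge c\,H(|x|),
\end{equation}
where either one of the following can be arranged, with constants $c,\kappa>0$:

\smallskip
i) $H(r)=r^{-\kappa}$;

\smallskip
ii) $H(r)=(1+|\log r|)^\kappa$, the graph $F(u)$ is $C^1$, the function $g$ is continuous in $\overline B_1$ with $|g(x)-1|\le\delta\,(1+|\log|x||)^{-1}$, and $u$ is a viscosity solution of \eqref{fb} with $G=g(x)\,t$.
\end{thm}

In both examples the ACF functional
$$\frac1{r^4}\int_{B_r}\frac{|\nabla u^+|^2}{|x|^{n-2}}\,dx\int_{B_r}\frac{|\nabla u^-|^2}{|x|^{n-2}}\,dx$$
tends to $\infty$ as $r\to0$. Hence it is not almost monotone for any anisotropic equation. The extensions indicated in \cite[Section 3.2]{DS1} allow $G$ to depend on $x$ in a H\"older continuous way. By ii), this cannot be relaxed to continuity unless $\F$ is isotropic.

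The condition a) is very restrictive, as the next statement shows.

\begin{cor}\label{corB}
Let $\F(M)=\min_i\max_j\tr(A_{ij}M)$, with finitely many positive definite matrices $A_{ij}$. Unless $\{\F=0\}$ is a hyperplane, that is, unless the equation is linear, all of b)--e) fail. In particular they fail for
$$\max\{\Delta u,\ \Delta u+\eps\,u_{11}\}=0,$$
for every $\eps>0$ and every $n\ge2$.
\end{cor}

The idea behind Theorem \ref{main2} is as follows. If we move the flat interface $\{x_n=0\}$ to $\{x_n=-\eps\psi(x')\}$, with $\psi=0$ near the origin, then the slopes of the two phases at the origin are multiplied, to first order, by $1+\eps N^\pm(\psi)$. Here $N^\pm$ are the nonlinear Dirichlet-to-Neumann maps of the two half-spaces. For the Laplacian $N^++N^-=0$, so one phase loses what the other gains. If instead $N^++N^-\not\equiv0$, we can make both phases gain, and we repeat the perturbation at infinitely many scales. We are thus led to an inverse problem, namely to find the equations for which $N^++N^-=0$. We show that such an equation is invariant under an oblique reflection across the hyperplane. This follows from the fact that a homogeneous equation is determined by its Dirichlet-to-Neumann map (Theorem \ref{uniq}), which may be useful elsewhere. Finally, reflections across all hyperplanes generate a copy of the orthogonal group.

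Several of the tools are borrowed. To linearize a Dirichlet-to-Neumann map and read the coefficients from its symbol is a standard device in inverse problems \cite{Is,KV}. The growth of the gradient near a $C^1$ boundary which fails the Dini condition is classical for one phase \cite{Wi}. The argument with reflections is the one used to characterize ellipsoids among convex bodies. For the sufficiency of a) we double the variables as in \cite{IL}, and couple them by a reflection as in \cite{AC}.

We do not characterize pairs of different operators in the two phases. Also, the dependence of $g$ on $x$ is essential in our examples, so Theorem \ref{main2} makes no claim about conditions $G$ which are independent of $x$.

The plan of the paper is the following. Section 2 collects definitions and known estimates, and reduces isotropy to the existence of reflections. In Section 3 we study the Dirichlet-to-Neumann maps and solve the inverse problem. Section 4 contains the proof of Theorem \ref{main2}. In the last section we treat isotropic equations and prove Theorem \ref{main} and Corollary \ref{corB}.

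\section{Preliminaries and definitions}

We write $x=(x',x_n)\in\R^{n-1}\times\R$. We denote by $B_r'$ the ball in $\R^{n-1}$, by $\R^n_\pm$ the half-spaces $\{\pm x_n>0\}$, and we set $B_r^+=B_r\cap\R^n_+$. Equations are understood in the viscosity sense.

\subsection{Fully nonlinear operators}
We denote by $\mathcal E(\lambda,\Lambda)$ the class of operators with $\F(0)=0$ and
$$\lambda\tr N\le\F(M+N)-\F(M)\le\Lambda\tr N\qquad\text{for all } N\ge0.$$
Equivalently, $\M^-(N)\le\F(M+N)-\F(M)\le\M^+(N)$ for all symmetric $M,N$, where $\M^\pm$ are the Pucci operators with constants $\lambda,\Lambda$. Constants which depend only on $n,\lambda,\Lambda$ are called universal.

The class $\mathcal S$ consists of the continuous functions $z$ with $\M^-(D^2z)\le0\le\M^+(D^2z)$. They satisfy the maximum principle, the Harnack inequality and the Hopf lemma. The difference of two solutions of $\F(D^2u)=0$ belongs to $\mathcal S$, and so do the directional derivatives of a solution, see \cite[Chapter 5]{CC}. In a bounded Lipschitz domain the Dirichlet problem has a unique solution. This solution is H\"older continuous up to the boundary, with uniform estimates, near the points where the data are Lipschitz.

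The equation depends only on the set
$$\Sigma:=\{M:\F(M)=0\}.$$
It will be convenient to normalize $\F$ in two different ways. Given a matrix $E\ge0$, $E\ne0$, let $\F_E(M)$ be the unique $t$ with $M-tE\in\Sigma$. If $M_0\in\Sigma$, $N\ge0$ and $t\ge0$, then
$$\lambda\tr N-\Lambda t\tr E\le\F(M_0+N-tE)\le\Lambda\tr N-\lambda t\tr E.$$
It follows that $\F_E$ is uniformly elliptic. It has the same sign as $\F$, hence the same solutions, and it is homogeneous when $\F$ is. We will use $E=I$ and $E=e_n\otimes e_n$.

By a \emph{reflection across a hyperplane} $\Pi\ni0$ we mean a linear map $R\ne I$, not necessarily orthogonal, with $R^2=I$ and $Rx=x$ for $x\in\Pi$.

\begin{lem}\label{group}
Let $\F\in\mathcal E(\lambda,\Lambda)$. Assume that for every hyperplane $\Pi\ni0$ there is a reflection $R$ across $\Pi$ with $R^t\Sigma R=\Sigma$. Then $\F$ is isotropic.
\end{lem}

\begin{proof}
Consider the group
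$$\mathcal G:=\{T:\ |\det T|=1,\ \ T^t\Sigma T=\Sigma\}.$$
We claim that it is compact. If $v,\bar v$ are orthonormal, there is $s>0$ with $v\otimes v-s\,\bar v\otimes\bar v\in\Sigma$. Also, if $a\,v\otimes v-b\,\bar v\otimes\bar v\in\Sigma$ with $a,b>0$, then $\lambda/\Lambda\le a/b\le\Lambda/\lambda$. Let $T\in\mathcal G$ have largest and smallest singular values $\sigma_1$ and $\sigma_n$. Choose $v,\bar v$ so that $T^tv$ and $T^t\bar v$ are orthogonal, with lengths $\sigma_1$ and $\sigma_n$. Since $T^t(v\otimes v-s\,\bar v\otimes\bar v)T\in\Sigma$, we obtain
$$\sigma_1^2/\sigma_n^2\le s\,\Lambda/\lambda\le(\Lambda/\lambda)^2.$$
Thus $\mathcal G$ is bounded, and it is clearly closed.

Averaging over $\mathcal G$ gives an invariant inner product, which we make the Euclidean one by a linear change of variables. The reflections in the hypothesis belong to $\mathcal G$, so they are now the orthogonal reflections across all hyperplanes. These generate $O(n)$.
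\end{proof}

\subsection{The free boundary condition}
We use the definition of \cite{DS1,BDS}.

\begin{defn}\label{visc}
A function $u\in C(B_1)$ is a viscosity solution of \eqref{fb} if it solves the equation in $\{u>0\}$ and in $\{u\le0\}^\circ$, and the following holds. Let $x_0\in F(u)$, $a,b>0$, and let $\phi\in C^2$ satisfy $\phi(x_0)=0$ and $|\nabla\phi(x_0)|=1$. If $a\phi^+-b\phi^-$ touches $u$ from below (resp.\ above) at $x_0$, then
$$a\le G(b,\nabla\phi(x_0),x_0)\qquad(\text{resp. }\ge).$$
\end{defn}

Allowing $a=0$ or $b=0$ would not affect any of our results.

\subsection{Boundary estimates}
The following estimates are due to Krylov and to Silvestre and Sirakov, see \cite{SS}. They require neither smoothness nor convexity of $\F\in\mathcal E(\lambda,\Lambda)$. The constants $C$ and $\alpha\in(0,1)$ are universal, and $\varphi$ denotes the restriction of $z$ to $B_1'\times\{0\}$.

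\smallskip
(E1) \emph{Let $z\in\mathcal S$ in $B_1^+$ and $K=\|z\|_{L^\infty}+\|\varphi\|_{C^2}$. There is an affine function $\ell$ with $|\nabla\ell|\le CK$ and $|z-\ell|\le CK|x|^{1+\alpha}$ in $B^+_1$. If $\F(D^2z)=0$, then the $C^{1,\alpha}$ norm of $z$ in the closure of $B_{1/2}^+$ is at most $CK$. The same holds near a $C^2$ portion of the boundary of a domain, with $C$ depending also on its $C^2$ norm.}

\smallskip
(E2) \emph{Let $\F(D^2z)=0$ in $B_1^+$ and $K=\|z\|_{L^\infty}+\|\varphi\|_{C^3}$. There is a quadratic polynomial $P$, with $\F(D^2P)=0$ and coefficients bounded by $CK$, such that}
$$|z-P|+|x|\,|\nabla z-\nabla P|\le CK|x|^{2+\alpha}\qquad\text{in } B_{1/2}^+.$$

The gradient bound in (E2) follows from the bound on $z-P$ by rescaling (E1), since $z-P$ solves the equation for $\F(D^2P+\cdot)\in\mathcal E(\lambda,\Lambda)$. We call $P$ the \emph{Taylor polynomial} of $z$.

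\section{The Dirichlet-to-Neumann map in a half-space}

Let $\D$ be the space of smooth functions on $\R^{n-1}$ which are bounded together with all their derivatives. For $\psi\in\D$ and $\F\in\mathcal E(\lambda,\Lambda)$, let $w^\pm_\psi$ be the bounded solution of
$$\F(D^2w)=0\quad\text{in }\R^n_\pm,\qquad w=\psi\quad\text{on }\{x_n=0\}.$$
Here the superscripts refer to the two half-spaces. The solution is obtained as a limit of solutions in large half-balls. If $z\in\mathcal S$ is bounded in $\R^n_+$ and $z\le0$ on the boundary, then a barrier in $B_R^+$ gives $z\le C\|z\|_{L^\infty}x_n/R$ in $B^+_{R/2}$, and so $z\le0$. Hence $w_\psi^\pm$ is unique, it is monotone in $\psi$, and
\begin{equation}\label{contr}
|w^\pm_{\psi_1}-w^\pm_{\psi_2}|\le\|\psi_1-\psi_2\|_{L^\infty}.
\end{equation}
We define
$$N^\pm(\psi):=\p_nw^\pm_\psi(0).$$
Notice that both derivatives are taken in the direction $e_n$.

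\begin{lem}[Stability]\label{stab}
Let $\F_j\to\F$ locally uniformly in $\mathcal E(\lambda,\Lambda)$, and let $\F_j(D^2z_j)=0$ in $\R^n_+$. Assume that the boundary values of $z_j$ converge in $C^2_{loc}$ to $\phi\in\D$, and that $\limsup_j\|z_j\|_{L^\infty(B_R^+)}$ is bounded independently of $R$. Then $z_j\to w^+_\phi$ in $C^1_{loc}(\overline{\R^n_+})$. If the boundary values are also bounded in $C^3_{loc}$, then the Taylor polynomials converge. The same holds in $\R^n_-$.
\end{lem}

\begin{proof}
The sequence is precompact in $C^1_{loc}$ by (E1). Any limit is a bounded solution with data $\phi$, so it equals $w_\phi^+$. The statement about the Taylor polynomials follows by passing to the limit in (E2).
\end{proof}

In the rest of this section $\F$ is homogeneous. We use the notation
$$\psi^\tau(x'):=\tau\,\psi(x'/\tau),\qquad\check\psi(x'):=\psi(-x').$$

\begin{lem}\label{prop}
Let $\psi,\phi\in\D$.

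a) $N^\pm(t\psi+c)=tN^\pm(\psi)$ for $t\ge0$ and $c\in\R$, and $N^\pm(\psi^\tau)=N^\pm(\psi)$ for $\tau>0$.

b) $N^-(\psi)=-N^+(\check\psi)$.

c) For every $r>0$,
$$|N^\pm(\psi+\phi)-N^\pm(\psi)|\le C\left(r^{-1}\|\phi\|_{L^\infty(\R^{n-1})}+r\,\|D^2\phi\|_{L^\infty(B_r')}\right).$$

d) As $\tau\to0$,
$$N^\pm(\psi+t\phi^\tau)\to N^\pm(\psi)+N^\pm(t\phi),$$
uniformly for $t$ in bounded sets.
\end{lem}

\begin{proof}
Part a) follows from homogeneity and uniqueness. For b), the map $x\mapsto-x$ preserves Hessians, so $w^-_\psi(x)=w^+_{\check\psi}(-x)$. Part c) is (E1), rescaled to $B_r^+$ and applied to $w^+_{\psi+\phi}-w^+_\psi\in\mathcal S$, together with \eqref{contr}.

For d), let $\ell$ be the affine part of $w^+_\psi$ at $0$. Let $\tau\to0$ and $t\to t_0$, and set
$$z_\tau(x):=\tau^{-1}\big(w^+_{\psi+t\phi^\tau}-\ell\big)(\tau x).$$
This function solves the equation. By \eqref{contr} and (E1),
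$$|z_\tau|\le|t|\,\|\phi\|_{L^\infty}+C\tau^\alpha|x|^{1+\alpha}\qquad\text{in }B^+_{1/\tau},$$
and its boundary values tend to $t_0\phi$ in $C^2_{loc}$. By Lemma \ref{stab},
$$N^+(\psi+t\phi^\tau)-N^+(\psi)=\p_nz_\tau(0)\to N^+(t_0\phi).$$
Since $N^+(t\phi)$ is continuous in $t$ by c), the convergence is uniform. The proof for $N^-$ is the same.
\end{proof}

Next we prove that the Dirichlet-to-Neumann map determines the equation.

\begin{thm}\label{uniq}
Let $\F,\tilde\F$ be uniformly elliptic and homogeneous, and let $w_\psi,\tilde w_\psi$ be the corresponding bounded solutions in $\R^n_+$. If
$$\p_nw_\psi=\p_n\tilde w_\psi\quad\text{on }\{x_n=0\}\qquad\text{for all }\psi\in\D,$$
then $\{\F=0\}=\{\tilde\F=0\}$.
\end{thm}

\begin{proof}
We write a symmetric matrix as $M=(Y,M_{nn})$ with $Y=(M',m)$. Here $M'$ is the upper left $(n-1)\times(n-1)$ block and $m=(M_{in})_{i<n}$. After normalizing with $E=e_n\otimes e_n$, we may assume that
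$$\F(M)=M_{nn}-f(Y),\qquad\tilde\F(M)=M_{nn}-\tilde f(Y),$$
where $f,\tilde f$ are Lipschitz and vanish at $0$. We have to show that $f=\tilde f$.

Let $P_\psi,\tilde P_\psi$ be the Taylor polynomials of $w_\psi,\tilde w_\psi$. By the hypothesis and (E2), they have the same values and the same normal derivatives on $\{x_n=0\}$. Therefore
\begin{equation}\label{hess}
D^2P_\psi=(Y,f(Y)),\qquad D^2\tilde P_\psi=(Y,\tilde f(Y)),
\end{equation}
with the same $Y=Y(\psi)=(D^2\psi(0),m(\psi))$.

\medskip
\emph{Step 1. The map $\psi\mapsto Y(\psi)$ is onto.}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For a unit vector $\xi\in\R^{n-1}$ set $\chi_\xi(x')=\chi(\xi\cdot x')$. By comparison, $w_{\chi_\xi}$ is nondecreasing in the direction $\xi$. Thus $\p_\xi w_{\chi_\xi}\in\mathcal S$ is nonnegative, not identically zero, and vanishes at $0$. The Hopf lemma gives $\p_\xi w_{\chi_\xi}(te_n)\ge ct$ for small $t$, and from (E2) we find
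\begin{equation}\label{hopf}
m(\chi_\xi)\cdot\xi>0.
\end{equation}

Given $M'$, choose $\psi_0\in\D$ with $D^2\psi_0(0)=M'$. For $q\in\R^{n-1}\setminus\{0\}$ let
$$\psi_q:=\psi_0+|q|\,\chi_{q/|q|}.$$
Then $D^2\psi_q(0)=M'$. By Lemma \ref{stab}, the map $q\mapsto m(\psi_q)$ is continuous on $\R^{n-1}$, including at $q=0$. If $|q|\to\infty$ and $q/|q|\to\xi$, then homogeneity and the same lemma give
$$|q|^{-1}m(\psi_q)=m(|q|^{-1}\psi_q)\to m(\chi_\xi).$$
In view of \eqref{hopf}, $m(\psi_q)\cdot q/|q|\to\infty$ as $|q|\to\infty$. By Brouwer's theorem the map $q\mapsto m(\psi_q)$ is onto.

\medskip
\emph{Step 2. The linearized equations have the same Dirichlet-to-Neumann map.}

Let $Y$ be a point at which both $f$ and $\tilde f$ are differentiable. Choose $\psi$ with $Y(\psi)=Y$, and write $P=P_\psi$, $\tilde P=\tilde P_\psi$. By \eqref{hess}, $\F$ is differentiable at $D^2P$ and $\tilde\F$ is differentiable at $D^2\tilde P$. We denote the differentials by $L$ and $\tilde L$. They are linear, uniformly elliptic operators with constant coefficients.

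Fix $\phi\in\D$. For small $\tau>0$ we set $\eta=\tau^{\alpha/2}$, where $\alpha$ is an exponent in (E2) valid for both operators, and
$$\psi_\tau:=\psi+\eta\tau^2\phi(\cdot/\tau),\qquad z_\tau(x):=\frac{(w_{\psi_\tau}-P)(\tau x)}{\eta\tau^2}.$$
Then $z_\tau$ solves the equation for the operator $\eta^{-1}\F(D^2P+\eta\,\cdot)$, which converges to $L$ as $\tau\to0$. By \eqref{contr} and (E2),
$$|z_\tau|\le\|\phi\|_{L^\infty}+C\tau^{\alpha/2}|x|^{2+\alpha}\qquad\text{in }B^+_{1/(2\tau)}.$$
The boundary values of $z_\tau$ differ from $\phi$ by $O(\tau/\eta)$ in $C^2_{loc}$. By Lemma \ref{stab}, $z_\tau$ converges in $C^1_{loc}$ to the bounded solution $z$ of $Lz=0$ with data $\phi$.

We define $\tilde z_\tau$ in the same way from $\tilde w_{\psi_\tau}$ and $\tilde P$. It converges to the bounded solution $\tilde z$ of $\tilde L\tilde z=0$ with data $\phi$. The hypothesis, applied to $\psi_\tau$ and to $\psi$, gives $\p_nz_\tau(0)=\p_n\tilde z_\tau(0)$. Hence
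\begin{equation}\label{lin}
\p_nz(0)=\p_n\tilde z(0).
\end{equation}

\medskip
\emph{Step 3. Conclusion.}

Write
$$L=\p_{nn}+2\sum_{i<n}b_i\,\p_{in}+\sum_{i,j<n}a_{ij}\,\p_{ij}.$$
The bounded solution with data $e^{ik\cdot x'}$, $k\ne0$, is $e^{ik\cdot x'+\mu(k)x_n}$, where
$$\mu(k)=-i\,b\cdot k-\Big(\sum a_{ij}k_ik_j-(b\cdot k)^2\Big)^{1/2}.$$
We apply \eqref{lin} with $\phi=\cos(k\cdot x')$ and $\phi=\sin(k\cdot x')$, and find that $L$ and $\tilde L$ have the same function $\mu$. Its imaginary part determines $b$, and then its real part determines $a_{ij}$. Thus $L=\tilde L$, which means that $Df(Y)=D\tilde f(Y)$. This holds for almost every $Y$ by Rademacher's theorem. Since $f(0)=\tilde f(0)$, we obtain $f=\tilde f$.
\end{proof}

We now consider the total first order gain of the two phases,
$$J(\psi):=N^+(\psi)+N^-(\psi).$$

\begin{prop}\label{refl}
Assume that $J(\psi)=0$ for all $\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$. Then there is a reflection $R$ across $\{x_n=0\}$ with $R^t\Sigma R=\Sigma$.
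\end{prop}

\begin{proof}
Let $\zeta\in C_c^\infty(B_2')$ be equal to $1$ in $B_1'$. If $\psi\in\D$ vanishes near $0$, we compare it with $\zeta(\cdot/r)\psi$ by Lemma \ref{prop} c) and let $r\to\infty$. This gives $J(\psi)=0$.

Assume next only that $\nabla\psi(0)=0$. We may subtract a constant so that $\psi(0)=0$. Then $\phi=-\zeta(\cdot/r)\psi$ satisfies $|\phi|\le Cr^2$ and $|D^2\phi|\le C$, and $\psi+\phi$ vanishes near $0$. By Lemma \ref{prop} c) we have $|J(\psi)|\le Cr$ for all small $r$. Hence
\begin{equation}\label{Jzero}
J(\psi)=0\qquad\text{whenever }\nabla\psi(0)=0.
\end{equation}

For arbitrary $\psi,\phi\in\D$, the gradient of $\psi+\phi^\tau$ at $0$ is $\nabla\psi(0)+\nabla\phi(0)$, and Lemma \ref{prop} d) gives
\begin{equation}\label{Jadd}
J(\psi+\phi^\tau)\to J(\psi)+J(\phi).
\end{equation}
By \eqref{Jzero} and \eqref{Jadd}, $J(\psi)=-J(\phi)$ whenever $\nabla\psi(0)=-\nabla\phi(0)$. Therefore $J(\psi)$ is a function of $\nabla\psi(0)$ alone. This function is additive by \eqref{Jadd} and positively homogeneous by Lemma \ref{prop} a), so it is linear: $J(\psi)=p\cdot\nabla\psi(0)$ for some $p\in\R^{n-1}$. Applying this to the translates of $\psi$, we get
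\begin{equation}\label{sum}
\p_nw^+_\psi+\p_nw^-_\psi=p\cdot\nabla\psi\qquad\text{on }\{x_n=0\}.
\end{equation}

Define the reflection $R(x',x_n):=(x'+x_np,\,-x_n)$ and the operator $\tilde\F(M):=\F(R^tMR)$, which is uniformly elliptic and homogeneous. The bounded solution for $\tilde\F$ in $\R^n_+$ with data $\psi$ is $\tilde w_\psi=w^-_\psi\circ R$. By \eqref{sum}, on the boundary
$$\p_n\tilde w_\psi=p\cdot\nabla\psi-\p_nw^-_\psi=\p_nw^+_\psi.$$
The conclusion follows from Theorem \ref{uniq}.
\end{proof}

We end the section with the perturbations which will be used in our construction. They have a positive total gain, and a parameter which controls how this gain is shared between the two phases.

\begin{prop}\label{family}
Assume that $\F$ is not isotropic. After a rotation of coordinates, there are functions $\psi_s\in C_c^\infty(B_1'\setminus\{0\})$, depending affinely on $s\in[-1,1]$, such that
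\begin{equation}\label{gain}
N^+(\psi_s)+N^-(\psi_s)\ge3\qquad\text{for all }s,
\end{equation}
\begin{equation}\label{share}
N^+(\psi_1)-N^-(\psi_1)\ge1,\qquad N^+(\psi_{-1})-N^-(\psi_{-1})\le-1.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{group} there is a hyperplane across which no reflection preserves $\Sigma$, and we rotate it to $\{x_n=0\}$. By Proposition \ref{refl} there is $\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$ with $J(\psi)\ne0$. Since $J(\check\psi)=-J(\psi)$ by Lemma \ref{prop} b), we may assume that $J(\psi)>0$.

Let $\phi\in C_c^\infty(\R^{n-1}\setminus\{0\})$ be even, nonnegative and not identically zero. Then $N^-(t\phi)=-N^+(t\phi)$ for all $t\in\R$. By the Hopf lemma $N^+(\phi)>0>N^+(-\phi)$, so we can choose $T>0$ such that
$$2N^+(-T\phi)<N^-(\psi)-N^+(\psi)<2N^+(T\phi).$$
Set $\psi_s=\psi+sT\phi^\tau$. If $\tau$ is small, Lemma \ref{prop} d) shows that $J(\psi_s)\ge J(\psi)/2$ for all $s\in[-1,1]$, and that $N^+(\psi_s)-N^-(\psi_s)$ is positive for $s=1$ and negative for $s=-1$. By Lemma \ref{prop} a), it remains to multiply the family by a large constant and to rescale it into $B_1'$.
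\end{proof}

\section{The construction of singular solutions}

In this section we prove Theorem \ref{main2}. We fix the family of Proposition \ref{family}, together with constants $\sigma\in(0,1)$ and $C_0$ such that
$$\psi_s=0\ \text{ in }B_\sigma',\qquad|\psi_s|\le C_0,\qquad|\nabla\psi_s|\le C_0.$$
Constants $C$ may now depend on this family. For $\rho\in(0,\sigma/8)$ we set
$$\theta:=\rho^2,\qquad\varphi_s(x'):=\rho\,\psi_s(x'/\rho).$$
The function $\varphi_s$ is supported in $\{\sigma\rho\le|x'|\le\rho\}$, which lies well between the scales $\theta$ and $1$. Given a function $\Psi$ on $B_1'$ we write
$$\Gamma(\Psi):=B_1\cap\{x_n=-\Psi(x')\},\qquad\Omega^\pm(\Psi):=B_1\cap\{\pm(x_n+\Psi(x'))>0\}.$$

The next lemma describes the effect of one perturbation on one phase. The term $\zeta$ accounts for the perturbations at all smaller scales.

\begin{lem}[Change of slope]\label{step}
There exist $\eta,\rho,\bar\eps>0$, with $2C_0\rho\le\eta$, such that the following holds for either choice of sign. Let $0<\eps\le\bar\eps$, $s\in[-1,1]$, and
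$$\Psi=\eps(\varphi_s+\zeta),\qquad\zeta(0)=0,\qquad|\zeta|\le C_0\rho\theta,\qquad|\nabla\zeta|\le C_0.$$
Assume that $u$ is continuous in the closure of $\Omega^\pm(\Psi)$, vanishes on $\Gamma(\Psi)$, and satisfies
$$\F(D^2u)=0,\qquad|u-x_n|\le\eta\eps\qquad\text{in }\Omega^\pm(\Psi).$$
Then $a:=\pm u(\pm\theta e_n)/\theta$ satisfies
\begin{equation}\label{slope}
|a-1-\eps N^\pm(\psi_s)|\le\tfrac14\eps,\qquad|u-ax_n|\le\tfrac14\eta\eps\theta\quad\text{in }\Omega^\pm(\Psi)\cap B_\theta.
\end{equation}
\end{lem}

\begin{proof}
We treat the upper phase, the other being identical. The constants $\eta\le1$ and $\rho$ are specified below, in this order. Suppose that the conclusion fails for a sequence $\eps_j\to0$, with corresponding $s_j,\zeta_j,\Psi_j,u_j$. The functions
$$w_j:=\frac{u_j-x_n}{\eps_j}$$
solve $\F(D^2w_j)=0$ in $\Omega^+(\Psi_j)$, are bounded by $\eta$, and equal $\varphi_{s_j}+\zeta_j$ on $\Gamma(\Psi_j)$. The domains and the boundary data are uniformly Lipschitz. Hence the $w_j$ have extensions to $B_{3/4}$ with uniformly bounded H\"older norm. Along a subsequence $s_j\to s$, $\zeta_j\to\zeta$ and $w_j\to w$ uniformly, where
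$$\F(D^2w)=0,\quad|w|\le\eta\quad\text{in }B_{3/4}^+,\qquad w=\varphi_s+\zeta\quad\text{on }\{x_n=0\}.$$

Let $\bar w$ be the solution in $B_{1/2}^+$ with boundary values $w(x)-\zeta(x')$, so that $|\bar w-w|\le C_0\rho\theta$. Let $W(x):=\rho\,w^+_{\psi_s}(x/\rho)$. Then $|W|\le C_0\rho$ and $W=\varphi_s$ on $\{x_n=0\}$. Since $\psi_s$ vanishes near $0$, (E1) gives
$$|W-N^+(\psi_s)\,x_n|\le C\rho^{-\alpha}|x|^{1+\alpha}\qquad\text{in }B^+_{\rho}.$$
The difference $\bar w-W$ belongs to $\mathcal S$, vanishes on the flat boundary, and is bounded by $\eta+2C_0\rho\le2\eta$. By (E1) there is a number $l$ with
$$|\bar w-W-l\,x_n|\le C_1\eta\,|x|^{1+\alpha},\qquad|l|\le C_1\eta,$$
where $C_1\ge1$ is universal. Recalling that $\theta=\rho^2$, these bounds add up to
$$|w-(N^+(\psi_s)+l)\,x_n|\le C\rho^\alpha\theta\qquad\text{in }B_\theta^+.$$

We choose $\eta=1/(10C_1)$, and then $\rho$ so small that $C\rho^\alpha\le\eta/20$ and $2C_0\rho\le\eta$. For large $j$ we obtain
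$$|w_j-(N^+(\psi_s)+l)\,x_n|\le\tfrac1{10}\eta\theta\qquad\text{in }\Omega^+(\Psi_j)\cap\overline B_\theta.$$
At the point $\theta e_n$ this says that $(a_j-1)/\eps_j$ differs from $N^+(\psi_s)+l$ by at most $\eta/10$. Since $|l|+\eta/10\le1/5$ and $N^+(\psi_{s_j})\to N^+(\psi_s)$, both inequalities in \eqref{slope} hold for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\eta,\rho,\bar\eps$ be as in Lemma \ref{step}. We fix a sequence $(\eps_k)_{k\ge0}$ of positive numbers with
\begin{equation}\label{seq}
\tfrac12\eps_k\le\eps_{k+1}\le\eps_k,\qquad\eps_0\le\bar\eps.
\end{equation}
The number $\eps_0$ will be taken small, and the constants below do not depend on $k$ or on the sequence.

\medskip
\emph{Step 1. A family of interfaces.}

For $\mathbf s=(s_k)_{k\ge0}\in Q:=[-1,1]^{\mathbb N}$ we define
$$\Psi(x'):=\sum_{k\ge0}\eps_k\,\theta^k\,\varphi_{s_k}(x'/\theta^k).$$
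The terms have disjoint supports. Thus $\Psi$ is smooth away from $0$, $\Psi(0)=0$, and $|\nabla\Psi|\le C_0\eps_k$ in $B'_{\theta^k}$. In $B_1'$ the rescaling $\Psi_k(x'):=\theta^{-k}\Psi(\theta^kx')$ has the form $\eps_k(\varphi_{s_k}+\zeta)$, with $\zeta$ as in Lemma \ref{step} and supported in $\{|x'|\le\rho\theta\}$.

Let $u\in C(\overline B_1)$ be the solution of
$$\F(D^2u)=0\ \text{ in }\Omega^+(\Psi)\cup\Omega^-(\Psi),\qquad u=0\ \text{ on }\Gamma(\Psi),\qquad u=x_n\ \text{ on }\p B_1.$$
The data are continuous, because $\Psi=0$ for $|x'|\ge\rho$. By the maximum principle $\pm u>0$ in $\Omega^\pm(\Psi)$, and $|u-x_n|\le\|\Psi\|_{L^\infty}\le\eta\eps_0$. We introduce the slopes at scale $\theta^k$ and the rescaled functions
$$a_k^\pm:=\pm\frac{u(\pm\theta^ke_n)}{\theta^k},\qquad u_k(x):=\frac{u(\theta^kx)}{a_k^\pm\,\theta^k}\quad\text{for }x\in\Omega^\pm(\Psi_k).$$
Notice that $a_0^\pm=1$. We claim that for all $k\ge0$
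\begin{equation}\label{ind}
|u_k-x_n|\le\eta\eps_k\ \text{ in }\Omega^\pm(\Psi_k),\qquad\left|\frac{a^\pm_{k+1}}{a^\pm_k}-1-\eps_kN^\pm(\psi_{s_k})\right|\le\frac{\eps_k}4.
\end{equation}
The first inequality holds for $k=0$. Assume that it holds for some $k$, and apply Lemma \ref{step} to $u_k$. We get the second inequality, and in particular $a=a^\pm_{k+1}/a^\pm_k\ge1/2$ if $\eps_0$ is small. We also get
$$|u_{k+1}-x_n|\le\frac{\eta\eps_k}{4a}\le\eta\eps_{k+1},$$
by \eqref{seq}. This proves the claim.

\medskip
\emph{Step 2. Balancing the two phases.}

We show that $\mathbf s$ can be chosen so that $a_k^+=a_k^-$ for all $k$. Set
$$d_k(\mathbf s):=\frac{a^+_{k+1}}{a^+_k}-\frac{a^-_{k+1}}{a^-_k}.$$
By \eqref{ind} and \eqref{share},
\begin{equation}\label{faces}
d_k(\mathbf s)>0\ \text{ if }s_k=1,\qquad d_k(\mathbf s)<0\ \text{ if }s_k=-1.
\end{equation}
Each $d_k$ is continuous on $Q$ with the product topology. Indeed, if $\mathbf s^j\to\mathbf s$, then the functions $\Psi^j$ converge uniformly and have bounded Lipschitz norm. The corresponding solutions are equicontinuous, and they converge to $u$ by the uniqueness for the Dirichlet problem.

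Let $\pi:\R\to[-1,1]$ be the nearest point projection. By the Schauder--Tychonoff theorem, the continuous map
$$\mathbf s\mapsto\big(\pi(s_k-d_k(\mathbf s))\big)_{k\ge0}$$
has a fixed point in $Q$. At a fixed point, $d_k>0$ forces $s_k=-1$ and $d_k<0$ forces $s_k=1$. Both possibilities contradict \eqref{faces}, so $d_k=0$ for all $k$.

We fix this $\mathbf s$ and write $a_k=a_k^+=a_k^-$. Adding the estimates \eqref{ind} for the two signs and using \eqref{gain}, we find
\begin{equation}\label{grow}
a_{k+1}\ge(1+\eps_k)\,a_k.
\end{equation}

\medskip
\emph{Step 3. The free boundary condition.}

In $B_1\setminus B_{\theta/4}$ the interface $\Gamma(\Psi_k)$ is the graph of $-\eps_k\varphi_{s_k}$. On each side of it, $u_k-x_n$ solves the equation, is bounded by $\eta\eps_k$, and has boundary values $\eps_k\varphi_{s_k}$. Let $A=\{\theta/2\le|x|\le1/2\}$. By (E1) and the interior estimates, $u_k$ is $C^1$ in $A$ up to $\Gamma(\Psi_k)$ from either side, and $|\nabla u_k-e_n|\le C\eps_k$ there. In terms of $u$,
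\begin{equation}\label{grad}
|\nabla u-a_ke_n|\le C\eps_ka_k\qquad\text{in }\theta^kA,\ \text{from either side of }\Gamma(\Psi).
\end{equation}
The annuli $\theta^kA$ cover $B_{1/2}\setminus\{0\}$. For $x\in\overline B_{1/4}$ with $x'\ne0$ we define
$$g(x):=\frac{|\nabla u^+|}{|\nabla u^-|}\big(x',-\Psi(x')\big),$$
and we set $g=1$ on $\{x'=0\}$. Then $g$ is continuous on $\{x'\ne0\}$. Since the same $a_k$ appears in \eqref{grad} on both sides,
\begin{equation}\label{gest}
|g(x)-1|\le C\eps_k\qquad\text{if }(x',-\Psi(x'))\in\theta^kA.
\end{equation}

\medskip
\emph{Step 4. The choice of $\eps_k$.}

From the definition of $a_k$ and from \eqref{grad} we have, for $\eps_0$ small,
$$\sup_{B_r}u^\pm\ge\theta\,r\,a_k\ \ \text{ if }\theta^k<r\le\theta^{k-1},\qquad|\nabla u|\ge\tfrac12a_k\ \ \text{ in }\theta^kA\setminus\Gamma(\Psi).$$

For i) we take $\eps_k=\eps_0$. By \eqref{grow}, $a_k\ge(1+\eps_0)^k=\theta^{-\kappa k}$ for some $\kappa>0$, which gives \eqref{blow} with $H(r)=r^{-\kappa}$.

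For ii) we take $\eps_k=\eps_0/(k+1)$, which satisfies \eqref{seq}. By \eqref{grow}, $a_k\ge(k+1)^{\eps_0/2}$, which gives \eqref{blow} with $H(r)=(1+|\log r|)^{\eps_0/2}$. Since $\eps_k\to0$, the function $\Psi$ is $C^1$. By \eqref{gest}, $g$ is continuous and $|g(x)-1|\le C\eps_0(1+|\log|x||)^{-1}$.

It remains to check Definition \ref{visc} in case ii). Suppose that $a\phi^+-b\phi^-$ touches $u$ from below at $x_0\in\Gamma(\Psi)\cap B_{1/4}$, $x_0\ne0$. Then $\nabla\phi(x_0)$ is the normal to $\Gamma(\Psi)$, and differentiating along it we find $a\le|\nabla u^+(x_0)|$ and $b\ge|\nabla u^-(x_0)|$. Hence $a\le g(x_0)\,b$. The case of a contact from above is analogous. At the origin no test function touches $u$ from either side, because $u(\pm\theta^ke_n)/\theta^k=\pm a_k\to\pm\infty$.

In both cases, the function $16\,u(x/4)$ has all the required properties in $B_1$, provided that $\eps_0$ is small depending on $\delta$.
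\end{proof}

\begin{rem}
Theorem \ref{main2} extends to operators which are homogeneous only at infinity. Assume that $\F_t:=t^{-1}\F(t\,\cdot)$ converges to $\F^*$ as $t\to\infty$, which is always the case for convex or concave $\F\in\mathcal E(\lambda,\Lambda)$, and that $\F^*$ is not isotropic. We take the family $\psi_s$ associated with $\F^*$ and prescribe $u=Kx_n$ on $\p B_1$. Then $(u_k-x_n)/\eps_k$ solves the equation for $\F_{t_k}$, where $t_k=a_k^\pm\eps_k\theta^{-k}$, and inductively $t_k\ge t_0=K\eps_0$. The compactness argument in Lemma \ref{step} applies to $\F_t$ for all large $t$. So if $K$ is large the rest of the proof is unchanged.
\end{rem}

\section{The isotropic case and the proof of Theorem \ref{main}}

We start with the product estimate.

\begin{prop}\label{acf}
If $\F$ is homogeneous and isotropic, then statement b) of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
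The estimate is trivial when $|x-y|$ is bounded below. By a covering argument we may therefore change variables linearly, and assume that $\Sigma$ is invariant under $O(n)$. After normalizing with $E=I$, we have $\F(O^tMO)=\F(M)$ for all $O\in O(n)$. By homogeneity we can multiply $u^+$ and $u^-$ by different positive constants, so we may assume that $|u|\le1$.

Fix $x_0\in B_{1/2}$, and let $\omega(r)=r-r^2/8$ and $h(x)=16|x-x_0|^2$. It suffices to show that for a large universal $L$
$$\Phi(x,y):=\sqrt{u^+(x)u^-(y)}-L\,\omega(|x-y|)-h(x)\le0\qquad\text{in }\overline B_{1/4}(x_0)\times\overline B_{7/8},$$
and then to take $x=x_0$. If $L\ge11$, then $\Phi\le0$ on the boundary of this set. Suppose that $\Phi$ has a maximum $\gamma>0$ at an interior point $(\bar x,\bar y)$. Then $u(\bar x)>0>u(\bar y)$, and in particular $\bar x\ne\bar y$. Near this point
$$\log u^+(x)+\log u^-(y)\le2\log Z(x,y),\qquad Z:=\gamma+L\,\omega(|x-y|)+h(x),$$
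with equality at $(\bar x,\bar y)$. Below, $Z$, $h$ and their derivatives are evaluated at this point.

Let $\eps>0$. By the theorem on sums \cite[Theorem 3.2]{CIL}, there are limiting superjets $(p,X_0)$ of $\log u^+$ at $\bar x$ and $(q,Y_0)$ of $\log u^-$ at $\bar y$, such that
$$p=\frac{2\nabla_xZ}Z,\qquad q=\frac{2\nabla_yZ}Z,\qquad\begin{pmatrix}X_0&0\\0&Y_0\end{pmatrix}\le D^2(2\log Z)+\eps I.$$
Set $X=X_0+p\otimes p$ and $Y=Y_0+q\otimes q$. The equations in the two phases and the homogeneity of $\F$ give
$$\F(X)\ge0,\qquad\F(-Y)\le0.$$
From the matrix inequality we obtain, for all $\xi,\zeta\in\R^n$,
$$X\xi\cdot\xi+Y\zeta\cdot\zeta\le\frac2Z\,D^2Z(\xi,\zeta)\cdot(\xi,\zeta)+\frac2{Z^2}\big(\nabla_xZ\cdot\xi-\nabla_yZ\cdot\zeta\big)^2+\eps(|\xi|^2+|\zeta|^2).$$

Let $e=(\bar x-\bar y)/|\bar x-\bar y|$ and $R=I-2e\otimes e$, and choose $\zeta=R\xi$. Then $\xi-\zeta=2(e\cdot\xi)e$, and
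$$D^2Z(\xi,\zeta)\cdot(\xi,\zeta)=-L(e\cdot\xi)^2+32|\xi|^2,\qquad\nabla_xZ\cdot\xi-\nabla_yZ\cdot\zeta=\nabla h\cdot\xi.$$
Since $|\nabla h|^2=64h\le64Z$, we conclude that
$$X+RYR\le\frac2Z\big(-L\,e\otimes e+96\,I\big)+2\eps I.$$
By the invariance of $\F$,
$$0\le\F(X)-\F(-RYR)\le\M^+(X+RYR)\le\frac2Z\big(-\lambda L+96\,n\Lambda\big)+2n\Lambda\eps.$$
If $L>96\,n\Lambda/\lambda$, we reach a contradiction as $\eps\to0$.
\end{proof}

The passage from the product estimate to Lipschitz continuity uses the familiar radial barriers, as in \cite[Section 3]{BDS}.

\begin{prop}\label{lip}
Statement b) of Theorem \ref{main} implies statement d).
\end{prop}

\begin{proof}
Let $u$ solve \eqref{fb}. Since the conclusion is local, we may assume after a rescaling that $|u|\le K$ in $B_1$, and prove it in $B_{1/4}$. Let $x_0\in B_{1/4}$ with $u(x_0)\ne0$, and let $d$ be the distance from $x_0$ to $\{u=0\}$. By the interior gradient estimates and the Harnack inequality, it suffices to bound $M:=|u(x_0)|/d$ when $d\le1/8$.

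Let $z\in\p B_d(x_0)$ be a zero of $u$. Then $z\in F(u)$. Otherwise $u\le0$ near $z$, and by the strong maximum principle $u$ would vanish near $z$, which contradicts the definition of $d$. Let
$$\phi(x):=\gamma^{-1}d^{\gamma+1}\big(|x-x_0|^{-\gamma}-d^{-\gamma}\big),$$
with $\gamma$ universal such that $\M^-(D^2\phi)>0$. Notice that $\phi=0$ and $|\nabla\phi|=1$ on $\p B_d(x_0)$.

Assume that $u(x_0)>0$. The Harnack inequality gives $u\ge cMd$ in $B_{d/2}(x_0)$, and b) gives $u^-\le CK^2d/M$ in $B_{2d}(x_0)$. We compare $u$ with a multiple of $\phi$ in $B_d(x_0)\setminus B_{d/2}(x_0)$, and the supersolution $\min\{u,0\}$ with a multiple of $\phi$ in $B_{2d}(x_0)\setminus B_d(x_0)$. We find that
$$c'M\,\phi^+-C'K^2M^{-1}\phi^-$$
touches $u$ from below at $z$. Hence $c'M\le G(C'K^2/M,\nu,z)$ for some $\nu$, which bounds $M$.

If $u(x_0)<0$, the same comparison for $-u$ shows that
$$C'K^2M^{-1}(-\phi)^+-c'M(-\phi)^-$$
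touches $u$ from above at $z$. Hence $G(c'M,\nu,z)\le C'K^2/M$. This bounds $M$, because $G\to\infty$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{acf} and \ref{lip} give a) $\Rightarrow$ b) $\Rightarrow$ d), and d) $\Rightarrow$ e) is clear. From b) we get $\sup_{B_r}u^+\cdot\sup_{B_r}u^-\le Cr^2$ for small $r$, so b) $\Rightarrow$ c). Finally, assume that a) fails. Then c) fails by Theorem \ref{main2} i), with any $\beta\in(1-\kappa,1)$, and e) fails by Theorem \ref{main2} ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Assume that $\F$ is isotropic. A linear change of variables preserves the form of $\F$, so we may assume that $\Sigma$ is invariant under $O(n)$. The normalized operator
$$\F_I(M)=\min_i\max_j\frac{\tr(A_{ij}M)}{\tr A_{ij}}$$
is then piecewise linear and invariant under $O(n)$. Consider the matrices which occur as its gradient on some open set. They form a finite set which is invariant under conjugation by $SO(n)$. Since $SO(n)$ is connected, each of them commutes with all rotations. Being symmetric with trace $1$, each of them equals $I/n$. Thus $\F_I(M)=\tr M/n$, and $\Sigma$ is a hyperplane. The corollary now follows from Theorem \ref{main}.
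\end{proof}

\end{document}
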